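\documentclass[11pt]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amssymb,tikz}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\gst}{g_{\mathrm{st}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rmks}{Remarks}
\newtheorem*{exas}{Examples}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}

\begin{document}

\title{On knots whose stable four--genus is not attained}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We encode finite sets of Wang tiles in alternating knots, so that the smooth four--genera of the multiples of the knot detect the periodic tilings. It follows that the infimum defining the stable four--genus need not be attained, which answers a question of Livingston, and that no algorithm decides whether it is attained.
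\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The subject of this paper is the growth of the four--genus of a knot under iterated connected sums. Knots are oriented, surfaces and 4--manifolds are smooth, and $g_4(K)$ is the least genus of a connected, oriented surface in $B^4$ with boundary $K$. We write $nK$ for the connected sum of $n$ copies of $K$, and $\overline K$ for the reverse of its mirror image. Since $g_4$ is subadditive, one can define the {\em stable four--genus}
\[
\gst(K)=\lim_{n\to\infty}\frac{g_4(nK)}{n}=\inf_{n\geq 1}\frac{g_4(nK)}{n}.
\]
Murasugi's bound~\cite{Mu65} and the additivity of the signature give
\begin{equation}\label{e:murasugi}
g_4(nK)\geq n\,\gst(K)\geq n\,|\sigma(K)|/2 .
\end{equation}
Let $\A(K)=\{n\geq 1\ |\ g_4(nK)=n\,\gst(K)\}$ be the set on which the infimum is attained.

The stable four--genus was introduced by Livingston~\cite{Liv10}, who showed that it need not be an integer and asked whether there is a knot for which $\A(K)$ is empty. Computations and estimates have since been obtained for sums of torus knots~\cite{Ba12,LV15}, alternating knots~\cite{BL17} and twist knots~\cite{Il20}, but as far as we know the question has remained open. An example requires an obstruction which applies to every multiple of $K$ and yet does not raise the limit. Additive invariants cannot provide one.

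We take such an obstruction from Lisca's work on 3--braid knots of finite concordance order~\cite{Lis17}. Lisca applies Donaldson's theorem~\cite{Do87} to the double branched cover of an arbitrary multiple of a knot. He controls the resulting lattice embeddings, uniformly in the number of summands, by means of a {\em Wu element}: a characteristic vector whose square equals the rank up to sign, and which is therefore the sum of an orthonormal basis. In his case the copies of the lattice interact in very few ways. We apply the method to knots for which the copies are forced to assemble into a tiled torus. The use of definite 4--manifolds to obstruct the equality $g_4=|\sigma|/2$ is well established, see e.g.~\cite{OS06}. The rigidity of the Goeritz lattice that we need (Lemma~\ref{l:wu}) was obtained in essence by McCoy and Park~\cite{MP26}, by a counting argument, and is related to work of Greene~\cite{Gr13}.

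The statement of our result uses some language from the theory of tilings. A {\em Wang tile} is a quadruple $t=(t_0,t_1,t_2,t_3)$ of positive integers, regarded as the colours of the right, top, left and bottom sides of a unit square. A {\em tile set} $T$ is a finite, nonempty set of Wang tiles. The torus
\[
Q=\R^2/(2\Z)^2
\]
is divided into four unit squares, and each covering space of $Q$ inherits a division into unit squares. A {\em tiling} of such a space assigns an element of $T$ to each square so that the two colours along each edge agree. Let $\D(T)$ be the set of all $n\geq 1$ such that some $n$--sheeted, possibly disconnected, covering space of $Q$ has a tiling. Thus $\D(T)\neq\emptyset$ if and only if the plane has a {\em periodic} tiling, that is, one invariant under a finite index subgroup of $\Z^2$.

\begin{exas}
(1) Let $T_k$ consist of the $2k$ tiles $(i+1,i,i,i)$, with colours read modulo $2k$. It tiles the plane, and the group of periods of every tiling is $2k\Z\times\Z$. Hence $\D(T_k)$ is the set of positive multiples of $k$.

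(2) Let $T\sqcup T'$ be the union of two tile sets, recoloured so as to have no colour in common. A tiling of a connected surface uses only one of the two. Hence $\D(T\sqcup T')$ is the closure of $\D(T)\cup\D(T')$ under addition.

(3) Berger~\cite{Be66} proved that there are {\em aperiodic} tile sets: they tile the plane, but $\D(T)=\emptyset$. There is one with eleven tiles~\cite{JR21}. Gurevich and Koryakov~\cite{GK72} proved that no algorithm decides whether a given tile set admits a periodic tiling.
\end{exas}

\begin{thm}\label{t:main}
There is an algorithm which, given a tile set $T$, produces an alternating diagram of a knot $K=K_T$, of signature $2r>0$, with the following properties:
\begin{enumerate}
\item $g_4(nK)=nr$ if and only if $n\in\D(T)$;
\item if $T$ tiles the plane then $g_4(nK)=nr+O(\sqrt n)$. In particular, $\gst(K)=r$ and $\A(K)=\D(T)$.
\end{enumerate}
\end{thm}

The first corollary answers Livingston's question and describes all the sets $\A(K)$.

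\begin{cor}\label{c:attained}
There is an alternating knot $K$ such that $g_4(nK)/n>\gst(K)$ for every $n\geq 1$. More generally, a set of positive integers equals $\A(K)$ for some knot $K$ if and only if it is closed under addition, and $K$ can then be chosen alternating.
\end{cor}

\begin{proof}
For the first statement take $T$ aperiodic. The set $\A(K)$ is always closed under addition, by~\eqref{e:murasugi} and subadditivity. A nonempty set of positive integers closed under addition is finitely generated, so by Examples~(1) and~(2) it equals $\D(T)$ for a set $T$ which tiles the plane.
\end{proof}

\begin{cor}\label{c:undecidable}
No algorithm decides, given an alternating diagram of a knot $K$, whether $\A(K)\neq\emptyset$, or whether $g_4(nK)=n|\sigma(K)|/2$ for some $n\geq1$. Among the diagrams with $\A(K)\neq\emptyset$, the number $\min\A(K)$ is not bounded by any computable function of the number of crossings.
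\end{cor}

\begin{proof}
Fix an aperiodic set $T'$. Given $T$, the knot $K=K_{T\sqcup T'}$ satisfies $\gst(K)=\sigma(K)/2$ and $\A(K)=\D(T)$. Either algorithm would therefore contradict~\cite{GK72}. So would a computable bound, because for each $n$ a finite search decides whether $n\in\D(T)$.
\end{proof}

\begin{rmks}
(1) Our lower bound relies on Donaldson's theorem, and we make no claim about the topological stable four--genus. The examples have $\gst\in\Z$, so they do not settle Livingston's related question of whether $\gst$ is always rational.

(2) The knot $K_T$ is a connected sum of special alternating knots of both signs. We have chosen its parameters to shorten the proofs, at the price of a very large crossing number.
\end{rmks}

Our methods leave the following case open. A positive answer would show that the equality $\gst(K)=|\sigma(K)|/2$ is itself undecidable.

\begin{problem}
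Is $\gst(K_T)>r$ whenever $T$ does not tile the plane?
\end{problem}

In Section~\ref{s:prelim} we construct $K_T$ and prove Proposition~\ref{p:embed}, which turns the equality $g_4(nK)=nr$ into a lattice embedding. In Section~\ref{s:latan} we extract a tiling from that embedding. In Section~\ref{s:proof} we build surfaces out of tilings and prove Theorem~\ref{t:main}.

\section{Preliminaries}\label{s:prelim}

A {\em graph} will be a finite, connected, bipartite graph $\Ga$ drawn in the plane, with its vertices coloured black and white and its edges oriented from black to white. Let $V$ and $E$ be its sets of vertices and edges, and give $\Z^E$ the standard positive definite product. The lattice of {\em flows} $\F(\Ga)=H_1(\Ga;\Z)\subset\Z^E$ is the orthogonal complement of the vectors $\sum_{e\ni v}e$, for $v\in V$. It is even, because every cycle has even length. The lattice of {\em cuts} $\C(\Ga)$ is generated by $V$ subject to the relation $\sum_{v\in V}v=0$. Here $v\cdot v=\deg v$ and, for $u\neq v$, the number of edges joining $u$ to $v$ is $-u\cdot v$. This lattice is positive definite of rank $|V|-1$.

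Replace each vertex by a disk in the plane and each edge by a band with one half--twist, all of the same handedness. We obtain a surface $F(\Ga)\subset S^3$, which we orient so that the black disks have the orientation of the plane. Its boundary $L(\Ga)$ comes with an alternating diagram, of which $F(\Ga)$ is a checkerboard surface. Call the other one $F^*(\Ga)$. By Gordon and Litherland~\cite[Theorem~3]{GL78}, we may fix the handedness once and for all so that the double covers of $B^4$ branched along pushed--in copies of $F(\Ga)$ and $F^*(\Ga)$ have intersection lattices $\F(\Ga)$ and $-\C(\Ga)$, respectively. In particular, if $L(\Ga)$ is a knot then
\[
\sigma(L(\Ga))=b_1(\Ga)=2g(F(\Ga)).
\]
The {\em wedge} of two graphs is formed by identifying two black vertices. It corresponds to the connected sum of the links and to the orthogonal sum of the lattices of flows.

Let $M$ be odd. To {\em add an ear} of length $M$ to an edge is to draw beside it a new path of $M$ edges with the same endpoints.

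\begin{lemma}\label{l:ears}
Any graph can be turned into a graph whose link is a knot by successively adding ears of length $M$. If $\Ga'$ is obtained from $\Ga$ by successively adding such ears, then every $x\in\F(\Ga')$ with $x\cdot x<M$ belongs to $\F(\Ga)$.
\end{lemma}

\begin{proof}
The diagram is connected, so if the link is not a knot then some crossing involves two different components. An ear added to the corresponding edge is a band joining these components, and it lowers the number of components by one. For the second statement, a flow which does not vanish on the last ear has square at least $M$. Remove that ear and argue by induction.
\end{proof}

We now fix a tile set $T$, with colours in $\{1,\ldots,c\}$, and construct $K_T$.

Call the four vertices of the square grid on $Q$ {\em nodes}, and the midpoints of the four squares {\em centres}. A {\em site} is a node or a centre. Join each centre to the four corners of its square by straight segments, called {\em diagonals}. The $16$ diagonals cut $Q$ into $8$ {\em diamonds}, one around each edge of the grid. Each diamond has four distinct sites as its corners. Each site is a corner of four distinct diamonds, which lie in the directions $d\pi/2$, for $d=0,1,2,3$. We shall use the following property:
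\begin{equation}\label{e:corners}
\text{\em two diamonds with a common side share no corners other than its ends.}
\end{equation}
Indeed, one of them surrounds a horizontal edge, and its corners are a row of nodes and a column of centres. The corners of the other are a column of nodes and a row of centres.

The {\em rose} is the union of the four loops, called {\em petals}, given in polar coordinates by
\[
\rho=\cos\bigl(\tfrac32(\theta-d\pi/2)\bigr),\qquad |\theta-d\pi/2|\leq\pi/3,\qquad d=0,1,2,3;
\]
see Figure~\ref{f:rose}. Away from the origin, opposite petals are disjoint and consecutive petals cross once. The double points divide each petal into three {\em arcs}, which we call first, middle and last in the order of increasing $\theta$.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.85]
\foreach \a in {0,90,180,270}{
 \draw[rotate=\a,thick] plot[domain=-60:60,samples=61,variable=\t]
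   ({2*cos(1.5*\t)*cos(\t)},{2*cos(1.5*\t)*sin(\t)});
 \draw[rotate=\a,dotted] (0,0)--(1.6,1.6);}
\begin{scope}[xshift=5cm]
 \draw[dotted] (-1.4,0)--(1.4,0);
 \draw[thick] (-.9,.9)--(-.35,0)--(-.9,-.9) (.9,.9)--(.35,0)--(.9,-.9) (-.35,0)--(.35,0);
 \node at (0,-1.5) {\small at a centre};
\end{scope}
\begin{scope}[xshift=9cm]
 \draw[dotted] (-1.4,0)--(1.4,0);
 \draw[thick] (-.9,.9)--(0,.35)--(.9,.9) (-.9,-.9)--(0,-.35)--(.9,-.9) (0,-.35)--(0,.35);
 \node at (0,-1.5) {\small at a node};
\end{scope}
\end{tikzpicture}
\caption{The rose, and the two ways of replacing a double point by a short edge. The diagonals are dotted.}
\label{f:rose}
\end{figure}

Place a small rose at each site. Its double points lie on the diagonals. We say that a petal {\em belongs} to the diamond containing its middle arc. Number the arcs of the eight roses from $1$ to $96$. For a diamond $q$, let $J_q$ be the set of the twelve numbers carried by the four petals belonging to $q$. Put
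\[
\la_j=100c\,(13^{97}+13^j),\qquad b_q=12+\sum_{j\in J_q}\la_j ,
\]
and fix an odd integer $M$ larger than every $b_q$.

We define a graph $G_s$ for each node $s$, and a graph $G_{s,t}$ for each centre $s$ and each $t\in T$, by modifying the rose at $s$ in three steps.

(a) Replace each double point by two trivalent vertices joined by a {\em short edge}, as in Figure~\ref{f:rose}. At a centre the short edge runs along the diagonal, so the two middle arcs meet at one of its ends. At a node it runs across the diagonal, so a first and a middle arc terminate at one end, while a middle and a last arc start at the other. In both cases each petal becomes a cycle made of three arcs and two short edges, and consecutive petals share exactly one short edge.

(b) Subdivide the arc numbered $j$ into $\la_j+\varepsilon$ edges, where the correction $\varepsilon$ is as follows. In $G_s$ it is $0$ for first arcs and $1$ for middle and last arcs. In $G_{s,t}$ it is
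\[
2t_0,\quad 2t_1,\quad -2t_2,\quad -2t_3
\]
for the middle arcs of the petals $d=0,1,2,3$, respectively, and $0$ for all other arcs. The $\la_j$ are even, so the result is bipartite: colour black the vertex $s$ and the terminal points of the first arcs, and colour white the other ends of the short edges.

(c) For each diamond $q$, choose one of its two nodes $s$. In $G_s$, add an ear of length $M$ to the central edge of the middle arc of the petal belonging to $q$. Call these eight ears {\em marked}. Finally, use Lemma~\ref{l:ears} to add further ears of length $M$ until every $L(G_s)$ and every $L(G_{s,t})$ is a knot.

A copy of $G_s$ or $G_{s,t}$ will be called a {\em block over $s$}. Suppose that a block is chosen over each corner of a diamond $q$. This puts tiles $t$ and $t'$ on the two sides of the grid edge inside $q$, say with $t$ to the left of, or below, $t'$. The four petals belonging to $q$ then have total length
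\begin{equation}\label{e:length}
b_q+2(t_0-t'_2)\qquad\text{or}\qquad b_q+2(t_1-t'_3),
\end{equation}
respectively. This equals $b_q$ exactly when the colours along the edge agree.

For $\ell$ even, let $\Theta_\ell$ be a cycle of length $\ell$ with one ear of length $M$, and put $B_\ell=L(\Theta_\ell)$. This is a genus one pretzel knot with $1$, $\ell-1$ and $M$ half--twists. It is a 2--bridge knot, hence invertible, so it depends neither on the drawing nor on the colouring of $\Theta_\ell$. Let $G$ be the wedge of the $4+4|T|$ graphs $G_s$ and $G_{s,t}$, and let $H$ be the wedge of the eight graphs $\Theta_{b_q}$. We define
\[
K=K_T=L(G)\,\#\,\overline{L(H)},\qquad 2r=\sigma(K)=b_1(G)-16>0.
\]
As a connected sum of alternating knots, $K$ has an alternating diagram, and every step of the construction is effective. Let $G_n$ and $H_n$ be the wedges of $n$ copies of $G$ and $H$, so that $nK=L(G_n)\#\overline{L(H_n)}$.

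\begin{prop}\label{p:embed}
Suppose that $g_4(nK)=nr$, and let $N$ be the number of edges of $G_n$. Then there is an even lattice $\La$ such that $\C(G_n)\oplus\F(H_n)\oplus\La$ embeds isometrically, with finite and odd index, in the standard positive definite lattice $\Z^N$.
\end{prop}

\begin{proof}
Let $S\subset B^4$ be a surface of genus $nr$ bounded by $nK$, and let $Z$ be the double cover of $B^4$ branched along $S$. Then $b_2(Z)=2nr$ and the signature of $Z$ is $\sigma(nK)=2nr$; see~\cite{KT76}. So its intersection lattice $\La$ is positive definite. Since $S$ is oriented, it is the transverse zero set of a section of a complex line bundle over $B^4$, that is, of a function $f\colon B^4\to\mathbb C$. Hence $Z=\{(p,z)\ |\ z^2=f(p)\}$ has trivial normal bundle in $B^4\times\mathbb C$. Therefore $Z$ is spin and $\La$ is even.

Let $X_1$ and $X_2$ be the double covers of $B^4$ branched along $F^*(G_n)$ and $F(H_n)$. The boundary connected sum $P=(-X_1)\natural X_2$ has boundary $-\partial Z$ and intersection lattice $\C(G_n)\oplus\F(H_n)$. Put $X=P\cup Z$. The group $H_1(\partial Z;\Z)$ has odd order, because $nK$ is a knot. By the Mayer--Vietoris sequence, $\C(G_n)\oplus\F(H_n)\oplus\La$ has finite and odd index in the intersection lattice of $X$. The latter is thus positive definite, of rank
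\[
(|V(G_n)|-1)+16n+2nr=|V(G_n)|-1+b_1(G_n)=N.
\]
By Donaldson's theorem~\cite[Theorem~1]{Do87}, a definite intersection lattice of a closed, oriented, smooth 4--manifold is standard.
\end{proof}

\section{Lattice analysis}\label{s:latan}

\subsection{The Wu element}

The proof of the next lemma follows~\cite[Section~3.1]{Lis17}; compare also~\cite[Claim~1]{MP26}.

\begin{lemma}\label{l:wu}
Let $\Ga$ be a graph with $N$ edges and let $\La'$ be an even lattice. If $\C(\Ga)\oplus\La'$ embeds in $\Z^N$ with finite and odd index, then $\La'$ embeds in $\F(\Ga)$.
\end{lemma}

\begin{proof}
Put $\hat v=v$ if the vertex $v$ is black and $\hat v=-v$ if it is white. Define the Wu element
\begin{equation}\label{e:wu}
W=\sum_{v\ \mathrm{black}}\hat v=\sum_{v\ \mathrm{white}}\hat v .
\end{equation}
Distinct vertices of the same colour are orthogonal. Hence $W\cdot\hat v=\hat v\cdot\hat v=\deg v$ for every $v$, and $W\cdot W=N$. As $\La'$ is even and orthogonal to $W$, the congruence $W\cdot x\equiv x\cdot x\pmod 2$ holds on $\C(\Ga)\oplus\La'$. The index is odd, so it holds on all of $\Z^N$. Thus the $N$ coordinates of $W$ are odd and their squares add up to $N$. We may therefore choose the orthonormal basis so that $W=e_1+\cdots+e_N$.

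If $\hat v=\sum_i a_ie_i$ then
\[
\sum_i a_i(a_i-1)=\hat v\cdot\hat v-W\cdot\hat v=0,
\]
so every $a_i$ is $0$ or $1$. By~\eqref{e:wu}, each $e_i$ occurs in $\hat u$ for exactly one black vertex $u$, and in $\hat v$ for exactly one white vertex $v$. The number of $e_i$ giving a specified pair $(u,v)$ is $\hat u\cdot\hat v$, which is the number of edges from $u$ to $v$. So we can identify the $e_i$ with the edges of $\Ga$ in such a way that $\hat v=\sum_{e\ni v}e$ for every $v$. The orthogonal complement of $\C(\Ga)$ is then $\F(\Ga)$.
\end{proof}

\subsection{Flows of prescribed square}

The lattice $\F(G_n)$ is the orthogonal sum of the lattices of flows of its blocks. There are $n$ blocks over each node and $n|T|$ blocks over each centre. We regard a petal of a block as a flow, whose square is its length.

\begin{lemma}\label{l:vectors}
Let $q$ be a diamond and let $x\in\F(G_n)$ satisfy $x\cdot x=b_q$. Then for each corner $s$ of $q$ there is a block $x(s)$ over $s$ such that
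\[
x=\sum_s\pm\gamma_s,
\]
where $\gamma_s$ is the petal of $x(s)$ belonging to $q$. Moreover, the tiles of the two blocks over centres have the same colour along the grid edge inside $q$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:ears}, $x$ vanishes on all ears. It therefore has a constant value along each oriented arc of each block. Let $\mu_j$ be the sum of the squares of these values over all the arcs numbered $j$, and put $\mu=\sum_j\mu_j$. Each arc has more than $100c\cdot13^{97}$ edges, while $b_q<100c\cdot13^{98}$. Hence $\mu\leq12$.

The value of $x$ on a short edge is, up to signs, the sum of its values on the two arcs at one end of that edge. Since $(a+b)^2\leq 2a^2+2b^2$ and each arc meets at most two short edges, the short edges contribute at most $4\mu\leq48$ to $x\cdot x$. The corrections $\varepsilon$ contribute at most $2c\mu\leq24c$ in absolute value. Thus $x\cdot x=b_q$ gives
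\[
\Bigl|\sum_j\mu_j\la_j-\sum_{j\in J_q}\la_j\Bigr|\leq 48+24c+12<100c .
\]
The left--hand side is a multiple of $100c$, so it vanishes:
\[
\mu\cdot13^{97}+\sum_j\mu_j13^j=12\cdot13^{97}+\sum_{j\in J_q}13^j.
\]
Both sides are expansions in base $13$. Therefore $\mu_j=1$ for $j\in J_q$, and $\mu_j=0$ otherwise.

It follows that $x$ vanishes on the blocks over sites which are not corners of $q$. In a block over a corner it vanishes on the arcs of the three petals not belonging to $q$, and hence on the two short edges which meet only those arcs. So there it is a multiple of the petal belonging to $q$. As $\mu_j=1$ for $j\in J_q$, the multiple is $\pm1$ for one block over each corner and $0$ for the others. The last assertion follows from~\eqref{e:length}.
\end{proof}

\begin{lemma}\label{l:orthogonal}
Let $x,y\in\F(G_n)$ satisfy $x\cdot x=b_q$, $y\cdot y=b_{q'}$ and $x\cdot y=0$.
\begin{enumerate}
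\item If $q=q'$, then $x(s)\neq y(s)$ for every corner $s$ of $q$.
\item If $q$ and $q'$ are the two diamonds adjacent to a diagonal with ends $s$ and $s'$, then $x(s)=y(s)$ if and only if $x(s')=y(s')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The product $x\cdot y$ is a signed sum of the lengths of the petals common to $x$ and $y$. Suppose there is at least one. Then $x\cdot y$ differs by at most $12+4c<100c$ from a sum $\sum_{j\in J}\pm\la_j$ with $\emptyset\neq J\subset J_q$. This sum is $100c$ times an integer which is not divisible by $13^{1+\min J}$, and so is not zero. Hence $x\cdot y\neq0$, a contradiction.

(2) By~\eqref{e:corners}, only blocks over $s$ and $s'$ contribute to $x\cdot y$. At each of these sites the petals belonging to $q$ and $q'$ are consecutive, so within one block they share exactly one edge. Thus $s$ contributes $\pm1$ if $x(s)=y(s)$, and $0$ otherwise. The same holds for $s'$, and the two contributions add up to zero.
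\end{proof}

\subsection{Conclusions}

We can now recover a tiling from the embedding.

\begin{thm}\label{t:lattice}
If the conclusion of Proposition~\ref{p:embed} holds, then $n\in\D(T)$.
\end{thm}

\begin{proof}
Lemma~\ref{l:wu}, applied with $\La'=\F(H_n)\oplus\La$, embeds $\F(H_n)$ in $\F(G_n)$. Each copy of $\Theta_{b_q}$ contains a cycle of length $b_q$. So $\F(G_n)$ contains $8n$ pairwise orthogonal vectors, divided into sets $U_q$ of $n$ vectors of square $b_q$.

Take a copy of the diamond $q$ for each $x\in U_q$. Let $q$ and $q'$ meet along a diagonal, and let $s$ be the node at its end. There are exactly $n$ blocks over $s$. By Lemma~\ref{l:orthogonal}(1), the map $x\mapsto x(s)$ is a bijection from $U_q$ to these blocks, and the same holds for $U_{q'}$. Hence each $x\in U_q$ determines a unique $y\in U_{q'}$ with $y(s)=x(s)$. Glue the corresponding copies of $q$ and $q'$ along the diagonal. Doing so for all diagonals, we obtain a closed surface $\widetilde Q$ and a map $\widetilde Q\to Q$ which is an $n$--sheeted covering away from the sites.

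By Lemma~\ref{l:orthogonal}(2), two glued diamonds select the same block at {\em both} ends of their common side. Let $s$ be any site. A lift of a small loop around $s$ passes through diamonds corresponding to vectors $x_0,\ldots,x_4$, with $x_0(s)=\cdots=x_4(s)$ and with $x_0$ and $x_4$ in the same set $U_q$. Lemma~\ref{l:orthogonal}(1) gives $x_4=x_0$. So $\widetilde Q\to Q$ is an unbranched covering, and the four diamonds around any point above a site select the same block there.

In particular each point above a centre, and hence each unit square of $\widetilde Q$, receives a tile. Every grid edge of $\widetilde Q$ lies in a diamond, and by Lemma~\ref{l:vectors} the colours along it agree.
\end{proof}

\section{The proof of Theorem~\ref{t:main}}\label{s:proof}

It remains to construct surfaces from tilings. We first build a cobordism in a thickened torus. Its genus will be too large by one, and the following application of surgery on pairs removes the excess.

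\begin{lemma}\label{l:surgery}
Let $Y=S^1\times S^1\times\R$, and let $S\subset Y\times[0,1]$ be a connected, oriented cobordism of genus $g$ from a link $A_1\sqcup\cdots\sqcup A_k$ to a link $A'_1\sqcup\cdots\sqcup A'_l$. Suppose that the components of each link lie in pairwise disjoint balls, and that $H_1(S;\Z)\to H_1(Y;\Z)$ is onto. Then
\[
g_4\bigl(A_1\#\cdots\#A_k\#\overline{A'_1}\#\cdots\#\overline{A'_l}\bigr)\leq g-1 .
\]
\end{lemma}

\begin{proof}
An embedding of $S^1\times\R\times[-1,2]$ in $S^3$ gives an embedding of $Y\times[-1,2]$ in $S^1\times S^3$. Thicken the given 3--balls to disjoint 4--balls in $Y\times[-1,0]$ and $Y\times[1,2]$. Then $S$ is properly embedded in the complement of their interiors in $S^1\times S^3$.

The map $H_1(S;\Z)\to H_1(S^1\times S^3;\Z)=\Z$ is onto and kills the boundary components. It therefore factors through the homology of the closed surface obtained by capping off $S$. A class in that group which maps to $1$ is primitive, so it is represented by a nonseparating simple closed curve $\delta$ in the interior of $S$. A tubular neighbourhood of $\delta$ in the pair $(S^1\times S^3,S)$ has the form $(S^1\times D^3,S^1\times D^1)$. Replace it by $(D^2\times S^2,D^2\times S^0)$. This turns $S$ into a connected, oriented surface $S'$ of genus $g-1$ with the same boundary.

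Homotopic circles in a 4--manifold are isotopic, so $\delta$ is isotopic in $S^1\times S^3$ to $S^1\times\{\mathrm{pt}\}$. Surgery on this circle, with either framing, yields $S^4$. Thus $S'$ lies in the complement of $k+l$ open balls in $S^4$. Join these into a single ball using neighbourhoods of $k+l-1$ disjoint arcs in $S'$. The complement is a standard 4--ball. It meets $S'$ in a connected surface of genus $g-1$ whose boundary is, up to orientations of the pair, the stated connected sum.
\end{proof}

The next lemma explains why the short edges were inserted differently at nodes and at centres. In it we draw each block close to its rose.

\begin{lemma}\label{l:flower}
Let $\Ga$ be a block over $s$. The interior of $F(\Ga)$ contains a compact subsurface $F'$ with connected complement, which is isotopic to a surface of the following form.
\begin{enumerate}
\item It consists of a disk at $s$, four thin bands following the petals of the rose, and the bands of the marked ears of $\Ga$.
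\item The band along a petal has one half--twist for each edge of that petal. These half--twists, and the marked ear if there is one, lie near the midpoint of the middle arc. Elsewhere the surface is flat and has the orientation of the plane.
\item At each double point one band passes over the other. Either the counterclockwise--later petal always passes over at nodes and under at centres, or it always passes under at nodes and over at centres.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a short edge, drawn horizontally. One petal passes through it from upper left to lower right, and the other from lower left to upper right. The band of the short edge has a half--twist, so the two petals can be drawn disjointly on it, and their projections cross once. Hence the four petals are represented by loops in $F(\Ga)$ meeting only at $s$. Let $F'$ be a thin neighbourhood of the union of these loops and the cores of the marked ears.

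The band along a petal acquires a half--twist from each edge that it traverses. Slide these along the band towards the midpoint of the middle arc. Their number is even and $s$ is black, so (1) and (2) hold.

The four crossings of a block differ by rotations about $s$, so they obey the same rule. The two ways of inserting a short edge differ by a quarter turn about the double point. This turn preserves heights and exchanges the two strands, so it changes which petal passes over. This proves (3).

Finally, the petals and the cycles of the marked ears are linearly independent in $H_1(\Ga;\Z)$, so $H_1(F';\Z)\to H_1(F(\Ga);\Z)$ is injective. As $H_2(F(\Ga);\Z)=0$, we get $H_2(F(\Ga),F';\Z)=0$. Therefore every component of $F(\Ga)\setminus F'$ meets $L(\Ga)$, which is connected.
\end{proof}

\begin{prop}\label{p:upper}
Let $\Pi\subset(2\Z)^2$ be a subgroup of index $n$. Assign an element of $T$ to each unit square of $\widetilde Q=\R^2/\Pi$, and let $m$ be the number of edges along which the colours disagree. Then $g_4(nK)\leq nr+m$.
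\end{prop}

\begin{proof}
The torus $\widetilde Q$ has $8n$ sites, $16n$ diagonals and $8n$ diamonds. At each site above a node $s$ draw $G_s$. At each site above a centre $s$ draw $G_{s,t}$, where $t$ is the assigned tile. We obtain surfaces $F_1,\ldots,F_{8n}$ lying in disjoint balls in $Y=\widetilde Q\times\R$. Let $A_i=\partial F_i$, and let $g$ be the sum of the genera of the $F_i$. We construct a cobordism $S\subset Y\times[0,1]$ starting at $A_1\sqcup\cdots\sqcup A_{8n}$.

\smallskip
{\em First step.} Let $F_i'\subset F_i$ be as in Lemma~\ref{l:flower}. The closure of $F_i\setminus F'_i$, pushed into $Y\times[0,1]$, is a connected cobordism $S_i$ from $A_i$ to $\partial F'_i$. If $F'_i$ contains $a_i$ marked ears, then $\chi(F'_i)=-3-a_i$. There is one marked ear for each diamond, so $\sum_i a_i=8n$ and
\[
\sum_i\chi(S_i)=(8n-2g)+24n+8n=40n-2g .
\]
Isotope each $F'_i$ to the form given by the lemma.

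\smallskip
{\em Second step.} For each diamond and each of its four sides, draw a segment inside the diamond, close and parallel to that side, joining the two middle arcs which end on it. Reconnect the two corresponding bands along this segment, as in Figure~\ref{f:reconnect}. To do so, add a flat band along the segment, and then cut along its core, prolonged across the two original bands. The surfaces involved are flat and have the orientation of $\widetilde Q$, so on the boundary this amounts to two oriented saddle moves. In all there are $2\cdot4\cdot8n=64n$ saddles.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.95]
\foreach \sx in {1,-1}{\foreach \sy in {1,-1}{
 \begin{scope}[xscale=\sx,yscale=\sy]
 \draw[thick] (-2.4,0) .. controls (-2,-.6) and (-1.7,-.3) .. (-1.4,0)
   .. controls (-1,.4) and (-.8,.7) .. (-.8,1.4);
 \draw[dashed] (-.95,.59)--(0,.59);
 \end{scope}}}
\draw[dotted] (-2.4,0)--(2.4,0);
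\fill (-2.4,0) circle (2.5pt) (2.4,0) circle (2.5pt);
\draw[->] (3,0)--(4,0);
\begin{scope}[xshift=7cm]
\foreach \sx in {1,-1}{\foreach \sy in {1,-1}{
 \begin{scope}[xscale=\sx,yscale=\sy]
 \draw[thick] (-2.4,0) .. controls (-2,-.6) and (-1.7,-.3) .. (-1.4,0)
   .. controls (-1,.4) and (-.6,.45) .. (0,.45);
 \draw[thick] (-.8,1.4) .. controls (-.8,.9) and (-.5,.8) .. (0,.8);
 \end{scope}}}
\draw[dotted] (-2.4,0)--(2.4,0);
\fill (-2.4,0) circle (2.5pt) (2.4,0) circle (2.5pt);
\end{scope}
\end{tikzpicture}
\caption{The projected cores of the bands near a diagonal, before and after the second step.}
\label{f:reconnect}
\end{figure}

We describe the resulting surface. Inside each diamond, the central portions of the four middle arcs have been joined into a simple closed curve. The band along it carries all the half--twists of the four petals and one marked ear, and its projection is disjoint from everything else. It is therefore a copy of $F(\Theta_\ell)$, where $\ell$ is given by~\eqref{e:length}. Move these $8n$ copies vertically into disjoint balls away from the rest.

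What remains consists of the disks at the sites and, along each diagonal, two untwisted bands which cross twice. Let $q$ and $q'$ be the diamonds adjacent to the diagonal. One band is made from the two petals belonging to $q$, and the other from the two belonging to $q'$. If $q'$ follows $q$ counterclockwise around one end of the diagonal, then $q$ follows $q'$ around the other. One end is a node and the other is a centre, so by Lemma~\ref{l:flower}(3) the same band passes over at both crossings. The two bands can thus be pulled apart. We are left with a subsurface of $\widetilde Q\times\{0\}$ whose complement consists of one disk for each diagonal and one for each diamond.

\smallskip
{\em Third step.} Cap off the boundary of this subsurface with those $24n$ disks.

\smallskip
We have obtained an oriented cobordism $S$ from $A_1\sqcup\cdots\sqcup A_{8n}$ to $B_{\ell_1}\sqcup\cdots\sqcup B_{\ell_{8n}}$, with
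\[
\chi(S)=(40n-2g)-64n+24n=-2g .
\]
It is built from the connected surfaces $S_i$ by attaching 1--handles and 2--handles. For each diagonal there is a 1--handle running parallel to it and joining the surfaces $S_i$ at its ends. The diagonals form the 1--skeleton of a cell decomposition of $\widetilde Q$. Hence $S$ is connected and $H_1(S;\Z)\to H_1(Y;\Z)$ is onto. As $S$ has $16n$ boundary components, its genus is $g-8n+1$. Put $B=B_{\ell_1}\#\cdots\#B_{\ell_{8n}}$. Lemma~\ref{l:surgery} gives
\[
g_4(A_1\#\cdots\#A_{8n}\#\overline B)\leq g-8n .
\]

Each graph $G_s$ or $G_{s,t}$ has been used at most $n$ times. So $L(G_n)$ is the connected sum of the $A_i$ and of the knots of the unused blocks. The latter bound Seifert surfaces of total genus $\frac n2 b_1(G)-g$, and therefore
\[
g_4(L(G_n)\#\overline B)\leq\tfrac n2 b_1(G)-8n=nr .
\]
By~\eqref{e:length}, $B$ is obtained from $L(H_n)$ by replacing $m$ of the summands $B_{b_q}$ with other knots $B_\ell$. Any two knots of this form are related by a cobordism of genus one: remove the band with $\ell-1$ half--twists and put it back with a different twisting. The statement follows.
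\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $K=K_T$ be the knot constructed in Section~\ref{s:prelim}. By~\eqref{e:murasugi} we have $g_4(nK)\geq nr$ for every $n$.

(1) If $g_4(nK)=nr$, then $n\in\D(T)$ by Proposition~\ref{p:embed} and Theorem~\ref{t:lattice}. Conversely, suppose that an $n$--sheeted covering space of $Q$ has a tiling, and let $n_1,\ldots,n_p$ be the degrees of its components. Proposition~\ref{p:upper} with $m=0$ gives $g_4(n_iK)\leq n_ir$ for each $i$. Hence $g_4(nK)\leq nr$.

(2) Suppose that $T$ tiles the plane, and let $k=\lfloor\sqrt n\rfloor$. Restrict a tiling to a square of side $2k$ and identify opposite sides. The result is a $k^2$--sheeted covering space of $Q$ on which the colours disagree along at most $4k$ edges. Since $n-k^2\leq2k$, Proposition~\ref{p:upper} and subadditivity give
\[
nr\leq g_4(nK)\leq k^2r+4k+2k\,g_4(K)\leq nr+\bigl(4+2g_4(K)\bigr)\sqrt n .
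\]
Thus $\gst(K)=r$, and $\A(K)=\D(T)$ follows from~(1).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba12} S.~Baader, \emph{Scissor equivalence for torus links}, Bull. Lond. Math. Soc. \textbf{44} (2012), 1068--1078.

\bibitem{BL17} S.~Baader and L.~Lewark, \emph{The stable 4--genus of alternating knots}, Asian J. Math. \textbf{21} (2017), 1183--1190.

\bibitem{Be66} R.~Berger, \emph{The undecidability of the domino problem}, Mem. Amer. Math. Soc. \textbf{66} (1966).

\bibitem{Do87} S.~K. Donaldson, \emph{The orientation of Yang--Mills moduli spaces and 4--manifold topology}, J. Differential Geom. \textbf{26} (1987), 397--428.

\bibitem{GL78} C.~McA. Gordon and R.~A. Litherland, \emph{On the signature of a link}, Invent. Math. \textbf{47} (1978), 53--69.

\bibitem{Gr13} J.~E. Greene, \emph{Lattices, graphs, and Conway mutation}, Invent. Math. \textbf{192} (2013), 717--750.

\bibitem{GK72} Yu.~Sh. Gurevich and I.~O. Koryakov, \emph{Remarks on Berger's paper on the domino problem}, Siberian Math. J. \textbf{13} (1972), 319--321.

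\bibitem{Il20} D.~Iltgen, \emph{A lower bound on the stable 4--genus of knots}, arXiv:2005.10197.

\bibitem{JR21} E.~Jeandel and M.~Rao, \emph{An aperiodic set of 11 Wang tiles}, Adv. Comb. (2021), Paper No.~1.

\bibitem{KT76} L.~H. Kauffman and L.~R. Taylor, \emph{Signature of links}, Trans. Amer. Math. Soc. \textbf{216} (1976), 351--365.

\bibitem{Lis17} P.~Lisca, \emph{On 3--braid knots of finite concordance order}, Trans. Amer. Math. Soc. \textbf{369} (2017), 5087--5112; arXiv:1504.03129.

\bibitem{Liv10} C.~Livingston, \emph{The stable 4--genus of knots}, Algebr. Geom. Topol. \textbf{10} (2010), 2191--2202.

\bibitem{LV15} C.~Livingston and C.~A. Van~Cott, \emph{The four--genus of connected sums of torus knots}, arXiv:1508.01455.

\bibitem{MP26} D.~McCoy and J.~Park, \emph{Special alternating links of minimal unlinking number}, arXiv:2603.10732.

\bibitem{Mu65} K.~Murasugi, \emph{On a certain numerical invariant of link types}, Trans. Amer. Math. Soc. \textbf{117} (1965), 387--422.

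\bibitem{OS06} B.~Owens and S.~Strle, \emph{Rational homology spheres and the four--ball genus of knots}, Adv. Math. \textbf{200} (2006), 196--216.

\end{thebibliography}

\end{document}
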